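\documentclass[10pt]{article}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\vspace{2mm}\noindent{\bf #1}}
\newcommand{\pf}{\vspace{2mm}\noindent{\it Proof.} }

\begin{document}

\title{{\bf Singularities of steady water waves with vorticity \\ on flows with counter-currents}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steady two-dimensional gravity waves with Lipschitz vorticity are studied in a class of weak solutions whose free surface is a simple curve. No symmetry, monotonicity or periodicity is assumed, and counter-currents may reach the surface. We prove that, unless the flow is a stream with a still free surface, the surface is regular outside a locally finite set. Each point of this set is a Stokes corner, a flat crest at which the velocity has a zero of finite integer order, or a cusp between two surface currents. For smooth vorticity, the surface and the flow are infinitely differentiable at every flat crest. Thus a stagnation point is either a corner of $120^\circ$ or no singularity at all. Local examples show that all three kinds of points occur.
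\end{abstract}

\section{Introduction}

In \cite{KK}, Kozlov and Kuznetsov showed how small Stokes waves bifurcate from shear flows with counter-currents, and they named global branches and waves of extreme height among the goals of that theory. Their construction requires a non-zero velocity on the free surface. This property can be lost at the end of a branch. What then remains is a weak solution with stagnation points on its surface, and one asks what such a wave looks like.

For irrotational waves the answer is Stokes's corner of $120^\circ$. With vorticity there may also be stagnation points with a horizontal tangent, and the surface current may reverse. We give a complete list of the singularities in this situation and prove that they are isolated.

\subsection{Statement of the problem}

We use the non-dimensional variables of \cite{KK}, in which the rate of flow and the acceleration due to gravity equal one, and write $2R$ for the constant denoted there by $3r$. The water domain ${\cal D}$ lies between the bottom $Y=0$ and the free surface $\Gamma$, and the stream function satisfies
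\begin{align}
&\Psi_{XX}+\Psi_{YY}+\omega(\Psi)=0\quad\mbox{in }{\cal D},\label{1}\\
&\Psi=0\quad\mbox{for }Y=0,\qquad \Psi=1\quad\mbox{on }\Gamma,\label{2}\\
&|\nabla\Psi|^2+2Y=2R\quad\mbox{on }\Gamma.\label{3}
\end{align}
The vorticity distribution $\omega$ is a Lipschitz function on $\RR$. Points of $\Gamma$ at the level $Y=R$ are called {\it stagnation points}. A pair $(\Psi,\Gamma)$ is a {\it weak solution} if the following assumptions hold.

\vspace{2mm}

\noindent (I) $\Gamma$ is a simple continuous curve running from $X=-\infty$ to $X=+\infty$ in the strip $0<Y\le R$. Its part below the level $Y=R$ is locally rectifiable.

\vspace{1mm}

\noindent (II) $\Psi\in C^2({\cal D})\cap C(\bar{\cal D})$ satisfies (\ref{1}) and (\ref{2}), and $\nabla\Psi$ is bounded on bounded subsets of ${\cal D}$.

\vspace{1mm}

\noindent (III) Condition (\ref{3}) holds almost everywhere with respect to harmonic measure. That is, after a conformal mapping of ${\cal D}$ onto a half-plane, $|\nabla\Psi|^2+2Y$ has the angular limit $2R$ at almost every point corresponding to $\Gamma$.

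\vspace{2mm}

The surface may overhang, and nothing is assumed about the sign of $\Psi-1$ or about the set of stagnation points. When $\Gamma$ is a simple curve, the weak solutions of Varvaruca satisfy (I)--(III); see \cite{Va}, Theorem~2.1.

\subsection{Background}

Stokes's conjecture for symmetric monotone irrotational waves was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}. Shargorodsky and Toland \cite{ST} studied irrotational weak solutions by means of Hardy spaces. Varvaruca and Weiss \cite{VW1} removed the assumptions of symmetry, monotonicity and isolatedness in the irrotational case. Work on the rotational problem falls into the following groups.

\vspace{2mm}

\noindent $\bullet$ Global branches of waves with critical layers are constructed in \cite{CSV,KM,Vh,WW}, and extreme waves on unidirectional flows in \cite{KL}.

\noindent $\bullet$ In the absence of stagnation, a classical free surface is analytic \cite{CE,Le}.

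\noindent $\bullet$ Varvaruca \cite{Va} proved that a symmetric monotone profile has either a corner of $120^\circ$ or a horizontal tangent at a stagnation point. Among the problems he left open are the structure of the set of stagnation points and the regularity of weak solutions away from it.

\noindent $\bullet$ Varvaruca and Weiss \cite{VW2} showed that, for an injective surface, a stagnation point is a Stokes corner, a horizontal cusp of water, or a horizontally flat point. They excluded flat points when the vorticity vanishes on the surface or has a suitable sign.

\noindent $\bullet$ Horizontal cusps are excluded by McCurdy \cite{Mc} without vorticity and by Du, Pu and Yang \cite{DPY} with it. Du and Yang \cite{DY} study flat (full-density) points for general vorticity by a modified Weiss formula. Growth estimates in the irrotational case are obtained in \cite{DYZ}.

\vspace{2mm}

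The works in the last three items concern the one-phase problem, in which $\Psi-1$ has one sign in the water. Some of them allow merely continuous vorticity or more general free boundaries, and in these respects they are not covered here. To our knowledge, it was not known whether corners can accumulate at a flat point, or whether the surface is smooth there. We know of no earlier classification that allows $\Psi-1$ to change sign.

\subsection{Stream solutions with a still free surface}

Let $U''+\omega(U)=0$, $U(R)=1$ and $U'(R)=0$. If $U(0)=0$, then $\Psi=U(Y)$ solves the problem with $\Gamma=\{Y=R\}$, and every point of $\Gamma$ is a stagnation point. This is a {\it stream with a still free surface} (see \cite{KK4}). It is the only exception in our theorems.

Streams that are nearly still explain the main difficulty. If the surface velocity $\kappa$ is small, the dispersion equation of \cite{KK} has a root close to $\kappa^{-2}$. Hence a current whose speed behaves like $|X|^m$ could carry waves of length and height about $X^{2m}$, and each of them could have a Stokes corner. Such waves are invisible after a blow-up on the scale $|X|$. The physical reason for their absence is that short waves grow when the current carrying them slows down \cite{LHS}, so they cannot die out at $X=0$. Sections~4 and 5 turn this observation into estimates.

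\subsection{Lipschitz vorticity: formulation of main results}

A point of $\Gamma$ is {\it regular} if, near it and for some $\alpha>0$, the curve $\Gamma$ is of class $C^{1,\alpha}$, the function $\Psi$ is of class $C^{1,\alpha}$ up to $\Gamma$, and $\nabla\Psi\neq0$.

\head{Theorem 1.1.} {\it Let $\omega$ be Lipschitz, and let $(\Psi,\Gamma)$ be a weak solution other than a stream with a still free surface. Then $\nabla\Psi$ is continuous up to $\Gamma$, and every bounded part of $\Gamma$ contains only finitely many points that are not regular. Each such point $(X_0,Y_0)$ is of one of the following kinds.

\vspace{1mm}

\noindent {\rm (A) Stokes corner.} Here $Y_0=R$. Near the point, $\Gamma$ is the graph of a function $\xi$ that is $C^1$ on either side of $X_0$, and $\xi'(X_0\pm0)=\mp1/\sqrt3$.

\vspace{1mm}

\noindent {\rm (B) Flat crest.} Here $Y_0=R$. Near the point, $\Gamma$ is the graph of a $C^1$-function $\xi$, and there are an integer $m\ge1$ and a number $a\neq0$ such that, as $X\to X_0$,
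\[ R-\xi(X)\sim\frac{a^2}{2}(X-X_0)^{2m},\qquad \Psi_Y(X,\xi(X))\sim a(X-X_0)^m . \]

\noindent {\rm (C) Cusp.} Here $Y_0<R$. Two $C^1$-arcs of $\Gamma$ issue from the point in the same direction, the water occupies the angle of $360^\circ$, and $\Psi-1$ changes sign in every neighbourhood of the point.}

\vspace{2mm}

In particular, a periodic wave other than a still stream has finite length and finitely many stagnation points per period. No surface has contact of infinite order with the level $Y=R$ unless it coincides with that level.

\subsection{Smooth vorticity: formulation of main results}

\noindent{\bf Theorem 1.2.} {\it Under the assumptions of Theorem~1.1, let $\omega$ be of class $C^\infty$ near the value $1$. Then, near every regular point and every flat crest, $\Gamma$ is a $C^\infty$-curve and $\Psi$ is of class $C^\infty$ up to $\Gamma$.}

\vspace{2mm}

Combining the two theorems, we obtain the following for the one-phase problem.

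\head{Corollary 1.3.} {\it Let $\omega\in C^\infty$, and let $(\Psi,\Gamma)$ be a weak solution for which $\Psi-1$ does not change sign near $\Gamma$. Then $\Gamma$ is infinitely smooth except at a locally finite set of Stokes corners.}

\vspace{2mm}

We do not assert that $\Gamma$ is analytic at a flat crest. The proofs are local, so they apply equally to deep water and to an uneven bottom. They are written for a vorticity that may also depend on $Y$, which includes stratified flows.

Several ideas come from earlier work. The use of Hardy spaces for weak solutions follows \cite{ST,Va}, and section~3.2 uses the monotonicity formula of \cite{VW1,VW2}. The function $E$ of section~4.2 is a local version of the flow force flux function of Kozlov, Lokharu and Wheeler \cite{KLW}. The Liouville argument in section~4.3 is related to the non-existence of solitary waves on deep water \cite{Hu,IT}.

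\section{Conformal form of problem (\ref{1})--(\ref{3})}

\subsection{Reformulation of the problem}

Fix $(X_0,Y_0)\in\Gamma$ and put $x=X-X_0$, $y=Y-R$, $z=x+iy$ and $\psi=\Psi-1$. The chosen point becomes $z_0=iy_0$ with $y_0\le0$, and
\begin{equation}
\Delta\psi+f(y,\psi)=0\ \ \mbox{in }{\cal D},\qquad \psi=0\ \ \mbox{and}\ \ |\nabla\psi|=q:=\sqrt{-2y}\ \ \mbox{on }\Gamma. \label{loc}
\end{equation}
Here $f=\omega(1+\psi)$, but any Lipschitz function of $(y,\psi)$ is allowed. Let $M>0$ bound $|f(y,\psi)|$ near $z_0$.

An arc of a small circle centred at $z_0$ cuts off from ${\cal D}$ a Jordan domain $G\subset\{y<0\}$ that coincides with ${\cal D}$ near $z_0$. Its diameter may be taken as small as we wish. If $y_0<0$, we require that $|y-y_0|<|y|$ on $\bar G$. In all cases
\begin{equation}
|y-y_0|\le|y-y_0|^{1/2}q\quad\mbox{on }\bar G. \label{yq}
\end{equation}

Let $Z$ map the half-plane $\{\zeta=s+it:\ t<0\}$ conformally onto $G$, with $Z(0)=z_0$. This map is continuous up to the boundary. Functions on $G$, including $x$ and $y$, are also regarded as functions of $\zeta$, and $\nabla_\zeta$, $\Delta_\zeta$ refer to $(s,t)$. By $J$ we denote an interval $(-s_0,s_0)$ with $Z(J)\subset\Gamma$. The words {\it near the origin} refer to the lower half-disc with diameter $J$, and we shorten $J$ finitely many times without notice. The facts (H1)--(H5) about Hardy classes are collected in Appendix~A.

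Put $w=\psi_y+i\psi_x$, so that $wZ'=\psi_t+i\psi_s$. Finally, let
\[ U''+f(y,U)=0,\quad U(y_0)=U'(y_0)=0,\qquad\mbox{and}\qquad v=\psi-U(y). \]

\head{Lemma 2.1.} {\it If $G$ is small enough, then
\begin{equation}
w=w_*+\mu\Theta,\qquad |w_*-U'(y)|\le C|v|, \label{sim}
\end{equation}
where $\Theta$ is bounded and holomorphic in $G$, $\mu\in C^{1/2}(\bar G)$ has no zeros, and $\mu(z_0)=1$. Unless the solution is a stream with a still free surface, $\Theta\not\equiv0$ and $y<0$ almost everywhere on $J$.}

\pf We have $\Delta v+\beta_0v=0$ with a bounded $\beta_0$, which we extend by zero outside $G$. In a small disc containing $\bar G$, this equation has a positive solution $\varphi\in W^{2,4}\subset C^1$ with $\varphi(z_0)=1$. The function $V=v/\varphi$ satisfies $\Delta V=-2\nabla\log\varphi\cdot\nabla V$. Hence $\chi=V_y+iV_x$ satisfies $|\chi_{\bar z}|\le C|\chi|$.

We apply the similarity principle \cite{Ve}. Let $\sigma\in C^{1/2}$ be the Cauchy transform of the bounded function $\chi_{\bar z}/\chi$ (taken to be zero where $\chi=0$), normalized by $\sigma(z_0)=0$. Then $\Theta=\E^{-\sigma}\chi$ is holomorphic and bounded. This gives (\ref{sim}) with $\mu=\varphi\E^\sigma$ and $w_*=U'+V(\varphi_y+i\varphi_x)$.

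If $\Theta\equiv0$, then $\psi=U(y)$ in $G$, and therefore in ${\cal D}$ by unique continuation. Thus $U(y)=0$ and $U'(y)^2=-2y$ on $\Gamma$. These relations cannot hold on an interval of values of $y$. Hence $y=y_0$ on $\Gamma$, and $y_0=0$ because $U'(y_0)=0$. This is a still stream.

If $\Theta\not\equiv0$, then $\Theta\ne0$ almost everywhere on $J$ by (H1). On the other hand, $y$ can vanish on $J$ only if $y_0=0$, and then $w=w_*=0$ at almost all its zeros. Hence these zeros form a null set.

\vspace{2mm}

From now on still streams are excluded. Note that (\ref{sim}) implies
\begin{equation}
|w_*|\le C(|y-y_0|+|\psi|). \label{w*}
\end{equation}

\subsection{H\"older continuity of the conformal mapping}

\noindent{\bf Lemma 2.2.} {\it If $G$ is small enough, then near the origin $Z\in C^{5/9}$ and $\psi\in C^{1,1/9}$ as functions of $\zeta$, up to $J$. The function $b(s)=\psi_t(s,0)$ satisfies $|b|=q|Z'|$ almost everywhere on $J$. The function $q^3$ is absolutely continuous on $J$, and
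\begin{equation}
|(q^3)'|\le3|b|. \label{q3}
\end{equation}
Moreover, $|y-y_0|\,|Z'|\le C+|K'|$ near the origin for some $K'\in H^1$.}

\pf Let $T>0$ solve $\Delta T=-1$ in $G$ with $T=0$ on $\partial G$. As a function of $\zeta$ it is the Green potential of $|Z'|^2$, whence $\int T(s,t)\,\D s\le|t|\,|G|$. The function $T+\frac12(y-y_0)^2$ is bounded and harmonic, so it equals $\Im K$ with $K$ holomorphic in $\zeta$, and
\begin{equation}
K'=T_t+iT_s+(y-y_0)Z'. \label{K}
\end{equation}

The open set $J'=\{s\in J:\ y(s)<0\}$ has full measure in $J$. By (I) and (H3), $Z$ is locally absolutely continuous on $J'$. Hence $Z'$, $K'$ and $\nabla_\zeta T$ have angular limits almost everywhere on $J$. Since $T\ge0$ and $T(s,0)=0$, the limit of $T_s$ is zero and the limit of $T_t$ is $-\tau\le0$. By Fatou's lemma, $\tau\in L^1(J)$.

The functions $\pm\psi-MT$ are subharmonic and vanish on $J$, so $|\psi|\le C|t|+MT$ near the origin. It follows that the angular limit $b$ of $wZ'$ is real, and that
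\begin{equation}
q|Z'|=|b|\le C+M\tau\quad\mbox{almost everywhere on }J. \label{btau}
\end{equation}
By (\ref{yq}), $|y-y_0|\,|Z'|\le\varepsilon(C+M\tau)$, where $\varepsilon^2$ is the diameter of $G$. Thus $(y-y_0)^2$ has an integrable derivative on $J'$. It vanishes on $J\setminus J'$, and so it is absolutely continuous on $J$. In the same way, $q^3$ is absolutely continuous and satisfies (\ref{q3}).

By (H4), $K'\in H^p$ near the origin for $p<1$. Its boundary values are integrable by (\ref{K}), so $K'\in H^1$ by (H1). Put $F=C/M-K'$, with $C$ from (\ref{btau}). Then
\[ |F-(C/M+\tau)|\le\varepsilon M\,(C/M+\tau)\quad\mbox{almost everywhere on }J. \]
Choose $G$ so that $\varepsilon M\le\sin(\pi/13)$. The harmonic functions $\tan(\pi/13)\Re F\pm\Im F$ then have non-negative boundary values on $J$. By (H2), they are bounded below near the origin. Hence, for a large constant $C_1$, the function $F+C_1$ takes values in the sector $|\arg|\le\pi/13$, and $|F+C_1|^6\le C\Re(F+C_1)^6$. A positive harmonic function has locally integrable boundary values. Therefore $F$, $\tau$ and $b$ belong to $L^6(J)$.

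Now (\ref{q3}) gives $q^3\in C^{5/6}(J)$, so $y\in C^{5/9}(J)$. By (H4), $Z\in C^{5/9}$ and $|Z'|\le C|t|^{-4/9}$ near the origin. Thus $|\Delta_\zeta\psi|+|\Delta_\zeta T|\le C|t|^{-8/9}$. After odd reflection, the integral of each Laplacian's modulus over a disc of radius $r$ is $O(r^{1+1/9})$, and the usual estimate of the Newtonian potential yields $\psi,T\in C^{1,1/9}$. The last assertion follows from (\ref{K}).

\subsection{The order of a point of the free surface}

\noindent{\bf Proposition 2.3.} {\it Put $W=\Theta Z'$. There are an integer $k\ge0$ and a real $a\neq0$ such that
\[ W(\zeta)=a\zeta^k(1+o(1))\quad\mbox{as }\zeta\to0,\qquad b(s)=s^k\beta(s), \]
where $\beta$ is H\"older continuous on $J$ and $\beta(0)=a$.}

\pf We have $\mu W=wZ'-w_*Z'$. By (\ref{w*}) and Lemma~2.2, $|W|\le C(1+|K'|)$, so $W\in H^1$ near the origin. By (\ref{yq}) and (\ref{w*}), $|w_*/w|\le C|y-y_0|^{1/2}$ on $J$. Since $Z\in C^{5/9}$, we obtain
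\begin{equation}
W=b\,\mu^{-1}(1-w_*/w)=b\,\bigl(1+O(|s|^{1/4})\bigr)\quad\mbox{almost everywhere on }J. \label{Wb}
\end{equation}
In particular, $W$ is bounded near the origin by (H1).

Let $\vartheta$ be the argument of $\mu^{-1}(1-w_*/w)$ on $J$. We may assume that $|\vartheta|\le\pi/8$. Put
\[ g(\zeta)=\frac1\pi\int_J\Bigl(\frac1{\zeta-s}+\frac1s\Bigr)\vartheta(s)\,\D s . \]
Then $\Im g$ is the Poisson integral of $\vartheta$. Hence $|\E^{-g}|^2\le C\Re\E^{-2g}$, so $\E^{-g}\in H^2$. The function $W\E^{-g}\in H^2$ is real on $J$, and by (H2) it is analytic across $J$. It is not identically zero, so it equals $a\zeta^k(1+O(\zeta))$. Therefore
\[ b(s)=as^k\,\E^{\Re g(s)}\bigl(1+O(|s|^{1/4})\bigr)\quad\mbox{almost everywhere on }J. \]

Split the integral defining $g$ at $|s|=2r$ and apply the theorem of M.~Riesz to the inner part. Since $\vartheta=O(|s|^{1/4})$, this gives $\|g\|_{L^p(-r,r)}\le C_pr^{1/4+1/p}$ for every $p\in(1,\infty)$. Thus $|g|\le r^{1/8}$ on $(-r,r)$ outside a set of measure at most $C_pr^{1+p/8}$. Take $p$ so large that $1+p/8\ge9(k+1)$. As $b\in C^{1/9}$, it follows that
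\[ \beta(s)=b(s)/s^k=a+O(|s|^{1/8})\quad\mbox{for {\it all} small }s\ne0. \]

Let $|s'|\le|s|$ and $n=18(k+1)$. If $|s-s'|\le|s|^n$, then
\[ |\beta(s)-\beta(s')|\le C|s|^{-k-1}|s-s'|^{1/9}\le C|s-s'|^{1/18}. \]
Otherwise $|\beta(s)-\beta(s')|\le C|s|^{1/8}\le C|s-s'|^{1/(8n)}$. So $\beta$ is H\"older continuous.

Finally, $W/\zeta^k$ is bounded near the origin by (H1). By (\ref{Wb}), its boundary values tend to $a$ as $s\to0$, and hence so does the function itself.

\vspace{2mm}

We call $k$ the {\it order} of $z_0$. It is the order of the zero of $b$. It does not depend on the choice of $G$ and $Z$, because two such maps differ by a map that is conformal across the real axis. Since $b(s)\ne0$ for small $s\neq0$, {\it all other points of $\Gamma$ near $z_0$ have order zero}.

\section{On regular points, cusps and corners}

\subsection{Points below the stagnation level}

\noindent{\bf Proposition 3.1.} {\it Let $y_0<0$. Then $k\le1$ and $w$ is continuous at $z_0$. If $k=0$, the point is regular, and $Z'$ is H\"older continuous up to $J$. If $k=1$, the point is a cusp.}

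\pf By (H3), $Z'\in H^1$ near the origin, and $|Z'|=|s|^k|\beta|/q$ on $J$. Hence $h=Z'/\zeta^k$ is bounded by (H1). So is $1/h=\Theta\zeta^k/W$. Thus $\log|h|$ is a bounded harmonic function with H\"older boundary values, and $\log h$ is H\"older continuous up to $J$. In particular,
\[ Z(\zeta)-z_0\sim h(0)\,\zeta^{k+1}/(k+1). \]
Since $Z$ is univalent in the half-plane, $k\le1$. The function $\Theta=W/Z'$ is continuous at the origin, and so is $w$. For $k=0$ the point is regular by Lemma~2.2. For $k=1$, the formula $Z'=\zeta h$ describes a cusp, and $\psi$ changes sign together with $b$.

\head{Remark 3.2.} If $f\in C^\infty$, then $Z$ and $\psi$ are smooth at a regular point. Indeed, let $Z'\in C^{l,\alpha}$. The equation $\Delta_\zeta\psi=-|Z'|^2f$ and Schauder's estimates give $\psi\in C^{l+2,\alpha}$. Hence $\log|Z'|=\log(|b|/q)\in C^{l+1,\alpha}(J)$, and so $Z'\in C^{l+1,\alpha}$. The bounds obtained in this way depend only on $f$, on $\sup|\psi|$, on the initial H\"older norm of $\log Z'$, and on upper and lower bounds for $q$.

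\subsection{Stagnation points of order zero}

In the rest of sections 3--5 we have $z_0=0$. We first note that, whatever the order,
\begin{equation}
|\Theta|^2+|\nabla\psi|^2\le C|y|\quad\mbox{near the origin}. \label{gr}
\end{equation}
Indeed, for large $C$, the bounded subharmonic function $|\Theta|^2+Cy$ has non-positive boundary values on $J$. It is therefore at most $C|t|$ near the origin. Moreover, $|\psi|\le C|t|$ by Lemma~2.2, and $|t|\le C|y|$ because $-y$ is a positive harmonic function. Now (\ref{gr}) follows from (\ref{sim}) and (\ref{w*}). In particular, $\nabla\psi$ is continuous at every stagnation point.

\head{Proposition 3.3.} {\it A stagnation point of order zero is a Stokes corner, and all other points of $\Gamma$ near it are regular.}

\pf By (\ref{q3}), $q^3$ is Lipschitz on $J$, so $Z\in C^{2/3}$ near the origin. By (\ref{gr}),
\begin{equation}
|Z'|=|W/\Theta|\ge C^{-1}|y|^{-1/2}. \label{low}
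\end{equation}
Also $|\psi|\le C|z|^{3/2}$, and the points of $\Gamma$ near $0$ with $y<0$ are regular.

Put $G_r=G\cap\{|z|<r\}$ and $S_r=G\cap\{|z|=r\}$. The vector fields
\[ \psi\nabla\psi\qquad\mbox{and}\qquad(|\nabla\psi|^2-2y)\,z-2(z\cdot\nabla\psi)\nabla\psi \]
have no flux through the regular part of $\Gamma$. They are $O(|y|)$, so the error caused by cutting them off near $y=0$ tends to zero. The divergence theorem thus gives, for almost every small $r$,
\[ \int_{G_r}|\nabla\psi|^2=\int_{S_r}\psi\psi_r+O(r^{7/2}),\qquad
r\int_{S_r}\bigl(|\nabla\psi|^2-2y-2\psi_r^2\bigr)=-6\int_{G_r}y+O(r^{7/2}). \]
Consequently, the bounded function
\[ {\cal M}(r)=r^{-3}\int_{G_r}(|\nabla\psi|^2-2y)-\frac32\,r^{-4}\int_{S_r}\psi^2 \]
satisfies ${\cal M}'=2r^{-3}\int_{S_r}(\psi_r-\frac{3}{2r}\psi)^2+O(r^{-1/2})$. Since $z\cdot\nabla\psi=\Im(zw)$, we conclude that
\begin{equation}
\int_{G_r}|z|^{-5}\Bigl(\Im(zw)-\frac32\psi\Bigr)^2\,\D x\,\D y\to0\quad\mbox{as }r\to0. \label{weiss}
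\end{equation}

The maps $Z_\lambda(\zeta)=\lambda^{-2/3}Z(\lambda\zeta)$ are locally bounded in $C^{2/3}$ as $\lambda\to0$. Let $Z_\infty$ be the limit of a subsequence. It also satisfies (\ref{low}). Furthermore, $\lambda^{-1}\psi(\lambda\zeta)\to at$ in $C^1$. The integral in (\ref{weiss}) is invariant under this scaling, so $\Im(Z_\infty/Z_\infty')=\frac32t$. Together with $Z_\infty(0)=0$, this yields $Z_\infty=A\zeta^{2/3}$ with $A\ne0$.

The derivative $Z_\infty'$ is bounded near every real $s\neq0$, so (\ref{low}) shows that $\Im Z_\infty(s)<0$. Hence, for small $\lambda$, the points $Z(\lambda s)$ with $1/2\le|s|\le4$ are regular, and the boundary values of $\log|Z_\lambda'|$ are bounded in a H\"older space there. By (\ref{low}) and (H5), $Z_\lambda'\to Z_\infty'$ uniformly for $1\le|s|\le2$.

We may therefore pass to the limit in $q|Z'|=|b|$ and obtain $-2|Z_\infty'|^2\Im Z_\infty=a^2$ at $s=\pm1$. Thus $\Im Z_\infty(1)=\Im Z_\infty(-1)$. So the image of $Z_\infty$, a sector of opening $2\pi/3$ in the lower half-plane, is symmetric about the vertical. The same identity determines $|A|$. The limit is therefore unique, and $\arg Z'(s)\to\mp\pi/6$ as $s\to\pm0$. This proves the proposition.

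\section{Proof of Theorem 1.1}

It remains to study a stagnation point of order $k=m\ge1$. By section~3, every other point of $\Gamma$ near it is regular or is a Stokes corner. We do not yet know that the corners stay away from it.

\subsection{Estimates near a stagnation point of positive order}

Since $y$ is bounded and harmonic in the half-plane,
\begin{equation}
Z'(\zeta)=-\frac1\pi\int_\RR\frac{y(s)}{(\zeta-s)^2}\,\D s. \label{Z'}
\end{equation}
By (\ref{q3}), $q^3\le C|s|^{m+1}$, so $|y(s)|\le C|s|^{4/3}$. The number $\pi^{-1}\int|y|s^{-2}\,\D s$ is thus finite and positive. We make it equal to one by a dilation of $\zeta$, and let $a$ refer to this normalization. We also extend $\psi$ by zero to the part of a small half-disc $\{|z|<r_0,\ y\le0\}$ outside $G$, keeping the notation $v=\psi-U$.

\head{Lemma 4.1.} {\it Near the origin, $q(s)\le C|s|^m$ and $|Z'|\ge C^{-1}$. For $|\zeta|\le3r$ and $r\to0$,
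\begin{gather}
|Z'-1|\le Cr^{1/3}+C(r^{2m}/|t|)^{1/3},\label{est1}\\
Z=\zeta+O(r^{4/3}),\qquad y=t\,(1+o(1))+O(r^{2m}). \label{est2}
\end{gather}
Moreover, $|\nabla v|\le C|z|^m$ and $v=v_m+o(|z|^{m+1})$, where $v_m=a\Im z^{m+1}/(m+1)$.}

\pf Let $|s_1|=r$ and $q_1=q(s_1)>0$. Choose $C_0$, independent of $r$, such that $|(q^3)'|\le C_0r^m$ for $|s|\le2r$. Put $L=q_1^3/(2C_0r^m)$, so that $L\le r/2$. On $I=[s_1-L,s_1+L]$ we have $q_1/2\le q\le2q_1$, and hence $|Z'|\le Cr^m/q_1$.

Let $\phi\ge0$ be a standard bump function on $I$ with $\int\phi=L$. By (\ref{Z'}),
\[ \int\phi\,\Re Z'\,\D s=\int y\,\phi^*\,\D s, \]
where $|\phi^*|\le C/L$, and $\phi^*(s)=-\pi^{-1}\int\phi(s')(s-s')^{-2}\,\D s'$ outside $I$. Thus $y\phi^*\ge0$ outside $I$. A fixed interval on which $y<0$ contributes at least $L/C$ to the right-hand side, and $I$ contributes at least $-Cq_1^2$. Therefore
\[ L/C\le Cq_1^2+CLr^m/q_1\le C'Lr^m/q_1, \]
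which proves that $q\le C|s|^m$. Hence $|\Theta|\le C|s|^m$ on $J$. By (H1), $|\Theta|\le C|\zeta|^m$, and so $|Z'|=|W/\Theta|\ge C^{-1}$.

For $|s|,|s'|\le4r$ we now have $|y(s)|\le Cr^{2m}$ and, by (\ref{q3}),
\[ |y(s)-y(s')|\le C(r^m|s-s'|)^{2/3}. \]
Split the integral (\ref{Z'}) at $|s|=4r$. The outer part is $1+O(r\log(1/r))$. The inner part is $O(r^{2m-1})+O(r^{2m/3}|t|^{-1/3})$. This proves (\ref{est1}), and integration gives the first formula in (\ref{est2}). The second follows from the same splitting of the Poisson integral for $y$.

Near $0$, the curve $\Gamma$ lies in the region $|y|\le Cx^{2m}$. Hence so does the part of the half-disc outside $G$, where $v=-U$. Together with (\ref{sim}), this gives $|\nabla v|\le C(|z|^m+|v|)$ almost everywhere. Since $v$ is Lipschitz and $v(0)=0$, we get $|\nabla v|\le C|z|^m$. In every closed sector inside the lower half-plane,
\[ v_y+iv_x=\mu W/Z'+O(|v|)=az^m(1+o(1)). \]
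Combined with the gradient bound, this yields the asymptotics of $v$.

\subsection{An inequality for the relative flow force}

Put $c(s)=as^m$. We treat the side $s>0$; the other side is obtained by reflection in the $y$-axis.

\head{Lemma 4.2.} {\it For every small $r$ there is a function $w_0=az^m+O(|y|)+o(r^m)$ such that $\delta=w-w_0$ is holomorphic and $|\delta|\le Cr^m$ for $|\zeta|<3r$. The harmonic function
\[ E(\zeta)=\Im\int_0^\zeta\delta^2Z'\,\D\zeta \]
satisfies the following estimates, uniformly for $0\le s\le2r$ as $r\to0$:
\begin{align}
E(s)&\ge\bigl(y(s)+c(s)^2/2\bigr)^2-o(r^{4m}),\label{E1}\\
|E(s+it)|&\le o(r^{4m})+Cr^{6m}/|t|\qquad\mbox{for }-r\le t<0.\label{E2}
\end{align}}

\noindent{\it Proof.} In the half-disc $B=\{|z|<4r,\ y<0\}$ we solve
\[ \Delta v_0=f(y,U)-f(y,\psi)\ \ \mbox{in }B,\qquad v_0=v\ \ \mbox{on }\partial B. \]
The right-hand side of the equation is Lipschitz and is $O(r^{m+1})$. So its $C^\alpha$-seminorm with $\alpha=1/(m+1)$ is $O(r^m)$. The boundary values vanish for $y=0$ and are bounded by $Cr^m|y|$. The barrier $Cr^m(|y|-y^2/(8r))$ shows that $|v_0|\le Cr^m|y|$. The maximum principle gives $v_0-v_m=o(r^{m+1})$, and Schauder's estimates up to the flat boundary give
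\begin{equation}
\nabla(v_0-v_m)=o(r^m),\qquad\nabla^2(v_0-v_m)=o(r^{m-1})\qquad\mbox{for }|z|\le7r/2. \label{v0}
\end{equation}

Put $\psi_0=U+v_0$ and $w_0=\psi_{0y}+i\psi_{0x}$. Then $u=\psi-\psi_0$ is harmonic in $G\cap B$, and $\delta=u_y+iu_x$ is holomorphic and is $O(r^m)$. The function $u$ vanishes on the circular part of the boundary, while $|u|=|\psi_0|\le Cr^{3m}$ on $\Gamma$. Hence $|u|\le Cr^{3m}$ in $G\cap B$. By (\ref{est1}), $E$ is continuous up to the real axis.

\vspace{1mm}

We first prove (\ref{E2}). In the rectangle considered,
\[ |\nabla_\zeta E|=|\nabla_\zeta u|^2/|Z'|\le Cr^{6m}/t^2 . \]
For fixed $A$, on the segment $s=0$, $|t|\le Ar^{2m}$, we have $\delta=o(r^m)$ and $|Z'|\le C$. Therefore $|E(-ir)|\le o(r^{4m})+Cr^{4m}/A$. As $A$ is arbitrary, $E(-ir)=o(r^{4m})$. Along $t=-r$, the function $E$ changes by $O(r^{6m-1})=o(r^{4m})$. Integrating upwards from this line, we obtain (\ref{E2}).

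\vspace{1mm}

We turn to (\ref{E1}). For $s>0$ the curve $\Gamma$ is locally piecewise $C^1$, and $w$ is continuous on it. Along $\Gamma$, the form $w\,\D z=b\,\D s$ is real, whence $w^2\,\D z=-2y\,\D\bar z$. Thus
\[ \D E=\D(y^2)-2\psi_{0x}\,b\,\D s+\Im(w_0^2\,\D z). \]
Put $S(x,y)=\int_0^y(\psi_{0y}^2-\psi_{0x}^2)\,\D y'$. Since $\psi_{0x}(x,0)=0$, differentiation shows that
\[ \Im(w_0^2\,\D z)=\D S+\Bigl(2\int_0^y\psi_{0x}\,\Delta\psi_0\,\D y'\Bigr)\D x. \]
The last coefficient is $O(r^{m-1}y^2)$. Because $y^2|Z'|=q^3|b|/4=O(r^{4m})$, this term contributes $O(r^{5m})$ to $E$. By (\ref{est2}) and (\ref{v0}), we have on $\Gamma$
\[ S=c(s)^2y+o(r^{4m}),\qquad\psi_{0x}=y\,\bigl(c'(s)+o(r^{m-1})\bigr). \]
Moreover, $-2y=b^2|Z'|^{-2}$ and $b=c\,(1+o(1))$. Integrating from $0$ to $s$, we get
\[ E(s)=y^2+c^2y+\int_0^sc^3c'\,|Z'|^{-2}\,\D s'+o(r^{4m}). \]

Now $c^3c'\ge0$ and $|Z'|^{-2}\ge2\Re(1/Z')-1$. The holomorphic function $1/Z'$ is bounded. By (\ref{est1}), it is $1+o(1)$ outside any strip $|t|\le\theta r$ with fixed $\theta>0$. Moving the path of integration into the half-plane, we obtain
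\[ \int_0^sc^3c'\,\frac{\D s'}{Z'}=\frac{c(s)^4}{4}+o(r^{4m}). \]
Hence $E\ge y^2+c^2y+c^4/4-o(r^{4m})$, which is (\ref{E1}).

\subsection{Proof of Theorem 1.1}

Take any sequence $r\to0$, put $\varepsilon=c(r)^2$, and rescale on the length of the short waves:
\begin{equation}
Z_r(\zeta)=\varepsilon^{-1}\bigl(Z(r+\varepsilon\zeta)-x(r)\bigr),\qquad E_r(\zeta)=\varepsilon^{-2}E(r+\varepsilon\zeta). \label{micro}
\end{equation}
By Lemmas 4.1 and 4.2, $|Z_r'|+|\nabla_\zeta E_r|\le C(1+|t|^{-1/3})$ on half-discs that exhaust the half-plane. Along a subsequence, $Z_r$ and $E_r$ converge to some $Z_\infty$ and $E_\infty$, locally uniformly up to the real axis. We list the properties of the limits.

By (\ref{est2}), the harmonic function $\rho=\Im Z_\infty-t+1/2$ is bounded. We have $Z_\infty'-1=\rho_t+i\rho_s$ and $|Z_\infty'|\ge C^{-1}$. By (\ref{sim}) and Proposition~2.3, $w/c(r)\to1/Z_\infty'$, while $w_0/c(r)\to1$. Hence
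\[ |\nabla_\zeta E_\infty|=|Z_\infty'-1|^2/|Z_\infty'|\le C|\nabla_\zeta\rho|^2 . \]
By (\ref{E2}), $|E_\infty|\le C/|t|$. Together with the gradient bound above, this shows that $E_\infty$ is bounded. Finally, (\ref{E1}) gives $E_\infty\ge\rho^2$ on the real axis. So $E_\infty\ge{\cal P}[\rho^2]$, where ${\cal P}$ denotes the Poisson integral.

The gradient of the Poisson kernel has modulus equal to the kernel divided by $|t|$. Therefore $|\nabla_\zeta\rho|^2\le{\cal P}[\rho^2]/t^2$, and so $|\nabla_\zeta E_\infty|\le CE_\infty/t^2$. Integrating from $t=-\infty$, we find that
\[ \sup_{t\le-\ell}E_\infty\le\frac C\ell\,\sup_{t\le-\ell}E_\infty\qquad\mbox{for every }\ell>0. \]
For $\ell>C$ this forces $E_\infty=0$ in $t\le-\ell$. Hence ${\cal P}[\rho^2]=0$, so $\rho\equiv0$ and $Z_\infty=\zeta-i/2$.

Since the sequence was arbitrary, $y(s)\sim-c(s)^2/2$ as $s\to0$. In particular, there are no other stagnation points near the origin, and all nearby points are regular. The boundary values of $\log|Z_r'|$ are locally bounded in a H\"older space, because $\beta$ is H\"older continuous and the rescaled $q^3$ is uniformly Lipschitz and tends to one. By (H5),
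\begin{equation}
\log Z_r'\ \mbox{is bounded in }C^\alpha\mbox{ and tends to zero uniformly for }|\zeta|\le1. \label{hol}
\end{equation}
Thus $Z'(s)\to1$ as $s\to0$. So $\Gamma$ is a $C^1$-graph near the origin, and $w=b/Z'\sim ax^m$ on it. This is (B). By (H3) and (H2), $Z'$ is also continuous in a closed half-disc about the origin.

Together with Propositions 3.1 and 3.3, this classifies all points of $\Gamma$ and proves the continuity of $\nabla\Psi$. In each case a punctured neighbourhood of the point on $\Gamma$ consists of regular points. Hence the other points form a locally finite set, and the proof of Theorem~1.1 is complete.

\section{Smoothness at a flat crest}

Now let $f\in C^\infty$ near $(0,0)$, and let $y=\eta(x)$ be the free surface near a flat crest of order $m$. We show that $\eta$ can be approximated by polynomials to any order.

\subsection{Comparison solutions}

Fix an integer $N\ge m+2$, and let $f_N$ be the Taylor polynomial of $f$ of degree $N$ at $(0,0)$. In this section $c(x)$ is a polynomial with $c=O(x^m)$, and $\eta^c=-c^2/2$. The Cauchy--Kovalevskaya theorem gives a function $\psi^c$, analytic near the origin, such that
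\[ \Delta\psi^c+f_N(y,\psi^c)=0,\qquad\psi^c=0\ \ \mbox{and}\ \ \partial_n\psi^c=c(x)\ \ \mbox{on }y=\eta^c(x). \]
Here the normal points upwards. Thus $\psi^c$ satisfies both boundary conditions in (\ref{loc}) on this curve.

\head{Lemma 5.1.} {\it If $\tilde c=c+\kappa x^{n-1}$ with $n\ge m+1$, then
\[ \psi^{\tilde c}-\psi^c=\kappa\Im z^n/n+O(|z|^{n+1}). \]}

\noindent{\it Proof.} The two curves differ by $O(x^{m+n-1})$, and $\nabla\psi^{\tilde c}=O(x^m)$ between them. So, on $y=\eta^c$, the difference $d=\psi^{\tilde c}-\psi^c$ satisfies $d=O(x^{n+1})$ and $d_y=\kappa x^{n-1}+O(x^n)$. Since $\Delta d$ is an analytic multiple of $d$, the lowest homogeneous term of $d$ is harmonic. As $\eta^c=O(x^2)$, the Cauchy data of this term on $y=0$ can be read off from the last two relations. This gives the assertion.

\vspace{2mm}

From now on $c=ax^m+O(x^{m+1})$ and $u=\psi-\psi^c$. The solution corresponding to the zero polynomial is $U+O(|y|^{N+1})$. Hence Lemmas 4.1 and 5.1 and part (B) of Theorem~1.1 give
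\begin{equation}
u=o(|z|^{m+1})\ \ \mbox{and}\ \ \nabla u=O(|z|^m)\ \ \mbox{in }G,\qquad\nabla u=o(|x|^m)\ \ \mbox{on }\Gamma. \label{u0}
\end{equation}
Furthermore,
\begin{equation}
|\Delta u|\le C(|u|+|z|^N). \label{Du}
\end{equation}
We say that a function is $O(r^\nu)$ {\it in the mean} if its root mean square over the points of its domain within distance $r$ of the origin is $O(r^\nu)$.

\subsection{A weighted estimate for the free surface}

\noindent{\bf Proposition 5.2.} {\it Let $3/2\le\nu\le N$. If $u=O(r^\nu)$ in the mean, then $\eta-\eta^c=O(r^{\nu-2/3})$ in the mean.}

\pf The polynomial $\Phi(z)=z+i\eta^c(z)$ is conformal near the origin and maps the real axis onto the curve $y=\eta^c$. We use it to change coordinates and keep the notation $x$, $y$, $w$. Relations (\ref{u0}) and (\ref{Du}) are preserved. The free surface becomes a $C^1$-graph $y=\rho(x)$ with $\rho=o(x^{2m})$ and $\rho'=o(1)$. At corresponding points, $|\rho|$ is comparable with $|\eta-\eta^c|$. It suffices to consider $x>0$.

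Bernoulli's condition now reads $|w|^2=Q$, where $Q=-2|\Phi'|^2\Im\Phi$. Put $w_0=\psi^c_y+i\psi^c_x$, $\delta=w-w_0$ and $\Pi=Q-|w_0|^2$. The analytic function $\Pi$ vanishes for $y=0$, and $\Pi=-2y(1+O(|z|))$. On $\Gamma$ we have
\[ \psi^c_y=ax^m(1+o(1)),\qquad\psi^c_x=max^{m-1}\rho\,(1+o(1)),\qquad u=-\psi^c=O(x^m\rho). \]
Bernoulli's condition takes the form $2\nabla\psi^c\cdot\nabla u+|\nabla u|^2=\Pi$. In view of (\ref{u0}), it yields
\begin{equation}
ax^mu_y=-\rho+o\bigl(|\rho|+x^m|\nabla u|\bigr)\quad\mbox{on }\Gamma. \label{uy}
\end{equation}
Since $w\,\D z$ is real along $\Gamma$, we also have the exact identity
\begin{equation}
\delta^2\,\D z=\Pi\,\D\bar z-2w_0\,(u_y\,\D x-u_x\,\D y)\quad\mbox{on }\Gamma. \label{exact}
\end{equation}

Put $\gamma=2\nu-4/3>1$. For $\varepsilon>0$ introduce the weights
\[ h(x)=x^{-1}(x+\varepsilon)^{1-\gamma},\qquad g=h/x. \]
Uniformly in $\varepsilon$, they satisfy $h\le x^{-\gamma}$, $g\le-h'\le Cg$ and $|g'|+|h''|\le Cg/x$. For small $\theta,x_0>0$ let
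\[ \Sigma=\{0<x<x_0,\ -\theta x<y<\rho(x)\}, \]
and consider
\[ I_1=\int_0^{x_0}g\rho^2\,\D x,\qquad I_2=\int_0^{x_0}g\,x^{2m}|\nabla u(x,\rho(x))|^2\,\D x,\qquad I_3=\int_\Sigma g|\nabla u|^2\,\D x\,\D y. \]
These integrals are finite by (\ref{u0}). For the same reason, the vertex of $\Sigma$ contributes nothing to the integrations by parts that follow.

Below, $C$ is independent of $\varepsilon$, $\theta$ and $x_0$. The symbol $o(1)$ denotes quantities that tend to zero with $x_0$, uniformly in $\varepsilon$. The symbol $O(1)$ denotes quantities that are bounded uniformly in $\varepsilon$ for fixed $\theta$ and $x_0$.

The hypothesis and summation over dyadic intervals give
\[ \int_\Sigma g\,x^{-2}\bigl(u^2+|\Delta u|^2\bigr)\,\D x\,\D y=O(1). \]
On the side $y=-\theta x$, interior estimates give $|u|+x|\nabla u|\le C_\theta x^\nu$. So the integrands arising on this side are $O(x^{-2/3})$, and the side contributes $O(1)$. The same is true of the side $x=x_0$.

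\vspace{1mm}

We derive three inequalities. First, multiply $\Delta u$ by $gu$ and integrate over $\Sigma$. Using $|u|\le Cx^m|\rho|$ on $\Gamma$ and $|g'uu_x|\le\frac12g|\nabla u|^2+Cgx^{-2}u^2$, we get
\begin{equation}
I_3\le C(I_1+I_2)+O(1). \label{I3}
\end{equation}

For the other two we use Stokes's formula. Since $\delta_{\bar z}=i\Delta u/2$, every weight $H$ satisfies
\begin{equation}
\Bigl|\int_{\partial\Sigma}H\delta^2\,\D z\Bigr|\le C\int_\Sigma\bigl(|H_{\bar z}|\,|\nabla u|^2+|H|\,|\nabla u|\,|\Delta u|\bigr)\,\D x\,\D y. \label{St}
\end{equation}
Take $H=gx^{2m}$. The right-hand side is then at most $o(1)I_3+O(1)$. On $\Gamma$,
\[ -\Re(\delta^2\,\D z)=(u_x^2-u_y^2+2\rho'u_xu_y)\,\D x\ge\bigl(\tfrac12|\nabla u|^2-2u_y^2\bigr)\,\D x. \]
Hence (\ref{uy}) gives
\begin{equation}
I_2\le CI_1+o(1)I_3+O(1). \label{I2}
\end{equation}

Finally, take $H=h+iyh'$, for which $H_{\bar z}=iyh''/2$. The right-hand side of (\ref{St}) is at most $C\theta I_3+O(1)$. By (\ref{exact}), on $\Gamma$ we have
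\[ \Im(H\delta^2\,\D z)=-h\Pi\,\D y-2h\psi^c_x(u_y-\rho'u_x)\,\D x+\rho h'\Re(\delta^2\,\D z). \]
We integrate the three terms in turn.

Let $\Lambda(x,y)=-\int_0^y\Pi\,\D y'$, so that $\Lambda=y^2(1+o(1))$ and $\Lambda_x=O(y^2)$. The first term equals $h\,\D\Lambda-h\Lambda_x\,\D x$. Integration by parts and the inequality $-h'\ge g$ show that its integral is at least $(1-o(1))I_1-O(1)$. By (\ref{uy}), the integral of the second term is $2mI_1+o(1)(I_1+I_2)$. The integral of the third is $o(1)I_2$, because $\rho=o(x^{2m})$. Therefore
\begin{equation}
I_1\le C\theta I_3+o(1)(I_1+I_2)+O(1). \label{I1}
\end{equation}

Choose first $\theta$ and then $x_0$ small enough. Then (\ref{I3}), (\ref{I2}) and (\ref{I1}) imply that $I_1=O(1)$. Letting $\varepsilon\to0$, we obtain $\int_0^{x_0}x^{-\gamma-1}\rho^2\,\D x<\infty$, which proves the proposition.

\subsection{Proof of Theorem 1.2}

Regular points are covered by Remark~3.2. At a flat crest we argue by induction over the non-integer numbers $\nu=m+7/8+j/4\le N$, $j=0,1,\dots$. The claim is that $u=O(r^\nu)$ in the mean for a suitable polynomial $c$. For $j=0$ it follows from (\ref{u0}).

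Assume the claim for $\nu$, and put $\nu'=\nu+1/4$. By Proposition~5.2, the boundary values of $u$ are $O(r^{\nu+m-2/3})$ in the mean, and hence $O(r^{\nu'})$. We pass to the variable $\zeta$. Since $Z'$ is continuous and $Z'(0)=1$, bounds in the mean are preserved, and $\Delta_\zeta u=O(r^\nu)$ in the mean.

Put $r_l=2^{-l}s_0$. Let $u_l$ be the sum of the Poisson and Green integrals in the half-plane whose data are the boundary values and the Laplacian of $u$, restricted to $r_l/2<|\zeta|\le r_l$. Subtract from $u_l$ its Taylor polynomial of degree $n_0=\lfloor\nu'\rfloor$ at the origin; this polynomial is harmonic and odd in $t$. The root mean square of the difference over $|\zeta|<r$ is at most
\[ Cr_l^{\nu'}(r/r_l)^{n_0+1}\quad\mbox{for }r\le r_l,\qquad Cr_l^{\nu'}(r/r_l)^{n_0}\quad\mbox{for }r\ge r_l. \]
So the sum of these differences converges and is $O(r^{\nu'})$ in the mean. The function $u$ minus this sum is harmonic and vanishes on $J$. It is therefore a series in the functions $\Im\zeta^n$, and only $n>\nu$ can occur.

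Using (\ref{est2}) to return to the variable $z$, we conclude that
\[ u=\kappa\Im z^n+O(r^{\nu'})\quad\mbox{in the mean}, \]
where the first term is present only if an integer $n$ lies between $\nu$ and $\nu'$. If $n=m+1$, then $\kappa=0$ by (\ref{u0}). If $n\ge m+2$, we replace $c$ by $c+n\kappa x^{n-1}$, which removes this term by Lemma~5.1. The induction is complete. By Proposition~5.2, for every $N$ there is thus a polynomial $\eta_N$ such that
\begin{equation}
\eta-\eta_N=O(r^{N-1})\quad\mbox{in the mean}. \label{poly}
\end{equation}

It remains to convert (\ref{poly}) into smoothness. In the scaling (\ref{micro}), the map $Z_r$ and the function $\varepsilon^{-3/2}\psi(r+\varepsilon\zeta)$ solve problem (\ref{loc}) with the nonlinearity $\varepsilon^{1/2}f(\varepsilon y,\varepsilon^{3/2}\psi)$. This function is bounded for $|\zeta|\le1$ by (\ref{gr}), and the rescaled $q$ is close to one. In view of (\ref{hol}), Remark~3.2 bounds every derivative of $Z_r$ at the origin uniformly in $r$. Hence
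\[ |\eta^{(l+1)}(x)|\le C_l|x|^{-2ml},\qquad l=0,1,\dots \]
On an interval $I$ of length $\ell$ containing $x$, the function $d=\eta-\eta_N$ satisfies the interpolation inequality
\[ |d^{(l)}(x)|\le C\Bigl(\ell^{-l-1/2}\|d\|_{L^2(I)}+\ell\sup_I|d^{(l+1)}|\Bigr). \]
Take $\ell=|x|^{2ml+1}/2$, and choose $N$ large for the given $l$. Then (\ref{poly}) shows that $d^{(l)}(x)\to0$ as $x\to0$. So every derivative of $\eta$ has a limit at the origin, and $\eta\in C^\infty$. The smoothness of $\psi$ follows from Schauder's estimates for the Dirichlet problem. This proves Theorem~1.2.

\section{Examples}

We check that no case can be removed from the local classification. The examples solve (\ref{loc}) in a neighbourhood of one point. We make no claim about their continuation down to a horizontal bottom.

\subsection{Corners and flat crests}

For $f=0$, Stokes's solution
\[ \psi=\frac23|z|^{3/2}\cos\frac32\Bigl(\arg z+\frac\pi2\Bigr),\qquad\Bigl|\arg z+\frac\pi2\Bigr|<\frac\pi3, \]
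gives case (A).

If $f$ is constant, the functions $\psi^c$ of section~5.1 are exact solutions. They give case (B) for every $m\ge1$ and every $a\ne0$. For odd $m$ the surface current reverses at the crest. Now let $m$ be even, $a>0$ and $f>0$. Then $\psi^c_y\ge0$ on the surface and $\psi^c_{yy}(0)=-f<0$. Hence $\psi^c_y>0$ and $\psi^c<0$ under the surface near the crest. So flat crests occur in the local one-phase problem as well.

\subsection{Cusps}

Let $f=0$, and put
\[ Z(\zeta)=-i+i\zeta^2+\zeta^3,\qquad b(\zeta)=\zeta\sqrt{2(1-\zeta^2)(4+9\zeta^2)},\qquad\psi=\Im\int_0^\zeta b\,\D\zeta. \]
We have $Z+i=i\,(\zeta\sqrt{1-i\zeta})^2$. The function $\zeta\sqrt{1-i\zeta}$ maps a small lower half-disc univalently into the lower half-plane, so $Z$ is univalent there. On the real axis, $\psi=0$ and $b^2=-2|Z'|^2\Im Z$. The velocity $w=b/Z'$ is bounded. This gives case (C), with two surface currents meeting at a vertical cusp. Flows of this kind above a submerged sink were computed in \cite{TV}.

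\section*{Appendix A. On Hardy classes}

A function $h$, holomorphic in a half-disc, belongs to $H^p$ if $|h|^p$ has a harmonic majorant. The facts (H1)--(H4) are the local forms of classical theorems; see \cite{Du}, Chapters 2--5, and \cite{Po}, Chapter~6. Conclusions about the interior hold in every smaller concentric half-disc.

\vspace{2mm}

\noindent (H1) If $h\in H^p$ for some $p>0$ and $h\not\equiv0$, then $h$ has non-zero angular limits almost everywhere, and $\log|h|$ is majorized by the Poisson integral of its boundary values. Hence $h\in H^{p'}$ if its values on the diameter belong to $L^{p'}$, where $p'\le\infty$. Likewise, $|h|\le C|\zeta|^k$ if $|h|\le C|s|^k$ on the diameter.

\vspace{1mm}

\noindent (H2) A function in $H^1$ is the Poisson integral of its boundary values. If these are real on the diameter, it continues analytically across the diameter. If they are continuous there, it is continuous up to the diameter.

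\vspace{1mm}

\noindent (H3) If $Z$ maps an open interval onto a locally rectifiable arc, then $Z'\in H^1$ near each point of the interval. Moreover, $Z$ is locally absolutely continuous there, and its derivative equals the angular limit of $Z'$ almost everywhere.

\vspace{1mm}

\noindent (H4) The Cauchy integral of an integrable function belongs to $H^p$ for $p<1$ (Kolmogorov). The Hilbert transform is bounded in $L^p$ for $1<p<\infty$ (M.~Riesz). If $\Im h$ is bounded and has $C^\alpha$ boundary values on the diameter, where $0<\alpha<1$, then $h\in C^\alpha$ up to the diameter and $|h'|\le C|t|^{\alpha-1}$ (Privalov).

\vspace{1mm}

\noindent (H5) Let the functions $h_j$ be holomorphic in a half-disc, continuous up to the diameter and convergent inside. Suppose that the real parts $\Re h_j$ are uniformly bounded below, and that their restrictions to the diameter are bounded in $C^\alpha$. Then the $h_j$ are bounded in $C^\alpha$ and converge uniformly up to the diameter.

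\vspace{2mm}

To prove (H5), add a constant so that $\Re h_j>0$. The Poisson representation of a positive harmonic function, together with the bounds on the diameter and at one interior point, bounds $\Re h_j$ uniformly in a smaller half-disc. It remains to apply Privalov's theorem and the Arzel\`a--Ascoli theorem.

\end{document}
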